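\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{problem}{Problem}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\bw}{\mathbf w}
\newcommand{\bm}{\mathbf m}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\rs}{rs}

\title[A rate of ultraflatness]{Mixed character sums and a rate of
ultraflatness for Littlewood polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every large $N$ we construct a polynomial with $N$ coefficients $\pm1$
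whose modulus is
\[
\sqrt N\Big(1+O\big(\exp(-c(\log N)^{1/3})\big)\Big)
\]
at every point of the unit circle. The recent proof that ultraflat Littlewood
polynomials exist gives no rate. We deduce bounds of the same strength in the
Mahler, Newman and merit factor problems. The main new ingredient is a cyclic
arrangement of mixed character sums, which replaces hypergraph packing at all
but one fixed scale.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{Littlewood polynomial} of length $N$ is a polynomial
$P(z)=\sum_{n<N}a_nz^n$ with every $a_n=\pm1$. Its $L_2$ norm on the unit
circle is $\sqrt N$, and we measure its flatness by
\[
D(P)=\max_{|z|=1}\left|\frac{|P(z)|}{\sqrt N}-1\right|.
\]
This paper concerns the following question, which goes back to Erd\H os and
Littlewood.

\begin{problem}\label{Q1}
How small can $D(P)$ be for a Littlewood polynomial of length $N$?
\end{problem}

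If complex coefficients of modulus one are allowed, then $D(P)$ can be as small
as a negative power of $N$, by work of Kahane \cite{Ka} and of Bombieri and
Bourgain \cite{BB}. Real coefficients are much harder. Balister, Bollob\'as,
Morris, Sahasrabudhe and Tiba \cite{BBMST} found Littlewood polynomials with
$|P(z)|\asymp\sqrt N$ on the circle. Very recently, OpenAI \cite{O1,O2} showed
that $D(P)$ can tend to zero, disproving a conjecture of Erd\H os. That argument
fixes an accuracy, applies the Pippenger--Spencer theorem to a hypergraph whose
edge size depends on the accuracy, and then lets $N\to\infty$. It states no
rate of convergence. Our main result supplies one, and it saves more than any
power of $\log N$.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ such that, for every sufficiently large
integer $N$, some Littlewood polynomial $P$ of length $N$ satisfies
\[
\Big||P(z)|-\sqrt N\Big|\le \sqrt N\exp\big(-c(\log N)^{1/3}\big)
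\qquad\text{for all }|z|=1 .
\]
\end{theorem}

In the other direction, a theorem of Erd\'elyi \cite{Er} gives
$D(P)\gg N^{-2/3}$. We do not obtain a power saving, so the true order in
Problem \ref{Q1} remains open.

\subsection{Application to the Mahler problem}
Mahler asked how close
\[
M_0(P)=\exp\Big(\int_0^1\log|P(e^{2\pi it})|\ud t\Big)
\]
can be to $\sqrt N$, and Newman asked the same about $\|P\|_1$. Bober, Klurman
and Shala \cite{BKS} determined the distribution of the mixed character sums
$\sum\chi(n)e^{2\pi in\theta}$ over intervals of length comparable to the
modulus. With these sums they reached the ratios $0.954\ldots$ and
$0.978\ldots$. By \cite{O2}, both ratios can tend to $1$. Theorem \ref{main}
immediately gives a rate.

\begin{corollary}
For every large $N$ there is a Littlewood polynomial of length $N$ with
\[
\|P\|_1\ge M_0(P)\ge\Big(1-\exp\big(-c(\log N)^{1/3}\big)\Big)\sqrt N .
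\]
\end{corollary}

\subsection{Merit factors}
The merit factor of $P$ is $N^2/(\|P\|_4^4-N^2)$. Jedwab, Katz and Schmidt
\cite{JKS} obtained the limiting value $6.34\ldots$ from quadratic characters,
and \cite{O1} shows that merit factors are unbounded. As
$\|P\|_4^4-N^2=\big\||P|^2-N\big\|_2^2$, we get the following.

\begin{corollary}
For every large $N$ there is a binary sequence of length $N$ with merit factor
at least $\exp(c(\log N)^{1/3})$.
\end{corollary}

\section{Roadmap to the proofs}\label{roadmap}

We write $e(x)=e^{2\pi ix}$ and $\T=\R/\Z$. Throughout, $K$ is a large integer
and
\[
\eps=2^{-K},\qquad L=\eps^{-30},\qquad \delta=10^{-4}.
\]
Implied constants are absolute, and $c$ is a positive absolute constant which
may change from line to line. For a sequence we put
$\hat x(\theta)=\sum x_ne(-n\theta)$. For a function on $\R\times H$, with $H$
a finite abelian group, we put
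\[
\hat X(\xi,\omega)=\int\E_{u\in H}X(t,u)e(-t\xi)\overline{\omega(u)}\ud t,
\qquad \|X\|^2=\int\E_{u\in H}|X(t,u)|^2\ud t .
\]
We identify $\mu\in\F_p$ with the character $y\mapsto e(\mu y/p)$.

As in \cite{BKS}, we begin with Poisson summation. If $\chi$ is the Legendre
symbol mod $q$, with Gauss sum $\tau(\chi)$, then
\[
\sum_n\chi(n)g(n/q)e(-n\theta)
=\overline{\tau(\chi)}\sum_{b\in\Z}\chi(b)\hat g(q\theta-b).
\]
Suppose $|\hat g|$ is constant on a set of representatives for $\R/\Z$ and
vanishes elsewhere. Then one value of $b$ contributes, and the mixed character
sum is flat. The difficulty is to have $g$ close to $\pm1$ as well. There are
five steps.

In Section \ref{sec:pulse} we find such a $g$ with $|g|<1$ and mean square
above $0.99$ on an interval. This step follows \cite{O1,O2}. It is the only
place where their packing lemma is used, and there the accuracy is fixed.

In Section \ref{sec:mart} we push $g$ towards $\pm1$ by a martingale with $K$
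steps, which we call \emph{levels}. Each level doubles the bandwidth and uses a
fixed proportion of the remaining slack $1-g^2$. The scheme is a band-limited
form of a recursion in \cite{O1}, and it also resembles Aleksandrov's
construction of inner functions \cite{Al}.

In Section \ref{sec:link} we replace the random signs and phases of the
martingale by functions on a finite group $Y\times W$. They are chosen so that
all pieces have disjoint spectra and the same spectral height. We call the
result a \emph{link}. The functions we use are relatives of the bent functions
of McFarland \cite{Mc} and Dillon \cite{Di}.

If we realized $Y\times W$ by residues of $n$, several values of $b$ would
contribute above, because different levels use different representatives for
$\R/\Z$. In Section \ref{sec:ring} we therefore take $K$ links in variables
$n_1,\dots,n_K$, arranged in a cycle. Each link reads its $W$-coordinates from
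the next three variables. Two contributing terms must then coincide as soon as
both have three consecutive links at level $1$. A truncation which preserves
the bound on the coefficients removes the remaining collisions.

In Section \ref{sec:round} we fill the small set where the Fourier transform is
still too small, and round the coefficients to signs.

There are $K$ links with $K$ levels each, and every level costs a factor
$e^{O(K)}$ in the length. The error is $e^{-cK}$. This explains the exponent
$1/3$.

\subsection{Proof of Theorem \ref{main}}
Call a real sequence $x\in\ell^1(\Z)$ \emph{$(N,\Delta)$-admissible} if there
are a function $a:[0,\frac12]\to[0,1]$ and a smooth real function $\phi$ on
$\{a>0\}$ such that:
\begin{itemize}
\item[(A1)] $|x_n|\le1+\Delta$ for all $n$;
\item[(A2)] $|N^{-1/2}\hat x-a\,e(-\phi)|\le\Delta$ on $[0,\frac12]$, and
$\int_0^{1/2}(1-a)\le\Delta$;
\item[(A3)] $a$ is $\Delta^3N$-Lipschitz, $0\le\phi'\le(1+\Delta)N$ and
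$|\phi''|\le\Delta^3N^2$.
\end{itemize}

\begin{proposition}\label{prop:adm}
There are absolute constants $c_0,C>0$ such that, for every large $K$, there is
an integer $N_0\le\exp(CK^3)$ with the following property. For every prime
$q>N_0$ there is an $(N_0q,e^{-c_0K})$-admissible sequence.
\end{proposition}

\begin{proposition}\label{prop:round}
Let $N$ be large and $N^{-1/10}\le\Delta\le(\log N)^{-100}$. Suppose that an
$(N,\Delta)$-admissible sequence exists. Then for every integer $N'$ with
$3\Delta^{1/10}\le N'/N-1\le5\Delta^{1/10}$ there is a Littlewood polynomial
$P$ of length $N'$ with $D(P)\ll\Delta^{1/25}$.
\end{proposition}

We use Ingham's theorem \cite{In} that $[x,x+x^{3/4}]$ contains
$\sim x^{3/4}/\log x$ primes. Given a large length $N'$, let
$K=\lfloor(\log N'/3C)^{1/3}\rfloor$ and $\Delta=e^{-c_0K}$. Then
$N_0\le N'^{1/3}$ and $\Delta=N'^{-o(1)}$. So there is a prime $q>N_0$ for
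which $N=N_0q$ satisfies the conditions of Proposition \ref{prop:round}. The
theorem follows. \qed

\section{A pulse of fixed quality}\label{sec:pulse}

Fix an even smooth function $\eta:\R\to[0,1]$ with
$\eta^{(j)}\ll_j\eps^{-j}$, equal to $1$ for $|y|\le\frac12-2\eps$ and to $0$
for $|y|\ge\frac12-\eps$. We need the following standard estimate, which holds
for any small value of $\eps$.

\begin{lemma}\label{lem:sp}
For real $B,t$ with $|B|\ge1$,
\[
\int\eta(y)e\Big(\frac{By^2}2-ty\Big)\ud y
=\frac{e\big(\frac{\sgn B}8-\frac{t^2}{2B}\big)}{|B|^{1/2}}
\left(\eta\Big(\frac tB\Big)
+O\Big(\frac{\eps^{-4}}{|B|(1+|t/B|)^2}\Big)\right).
\]
\end{lemma}

\begin{proof}
By Fourier inversion and the Fresnel integral, the bracket is exactly
$\int\hat\eta(s)e(st/B)e(-s^2/2B)\ud s$. The function
$\hat\eta(s)(e(-s^2/2B)-1)$ and its first two derivatives are
$O(\eps^{-4}|B|^{-1}(1+|s|)^{-2})$. Integrate by parts twice if $|t/B|>1$.
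\end{proof}

Say that a real trigonometric polynomial $F$ on $\T^m$ is \emph{balanced} by
$v\in\R^m$ if $|\hat F(k)|^2=|k\cdot v|$ for every $k$ in its spectrum. The
next lemma is an exact version of an approximate statement in \cite{O2}, and
the proof follows the same plan.

\begin{lemma}\label{lem:bal}
There is a balanced $F$ with $|F|\le1-2\delta$ and $\|F\|_2^2\ge1-8\delta$,
whose spectrum consists of at least four vectors, all primitive.
\end{lemma}

\begin{proof}
Put $f_0=0$ and $f_j=f_{j-1}+\frac12(1-f_{j-1}^2)\cos2\pi z_j$. Then
$|f_j|\le1$ and
$\|f_j\|_2^2-\|f_{j-1}\|_2^2\ge\frac18(1-\|f_{j-1}\|_2^2)^2$, so
$\|f_j\|_2\to1$. The last non-zero coordinate of every frequency is $\pm1$. Fix
$f=(1-3\delta)f_j$ with $j\ge2$ and $\|f\|_2^2\ge1-7\delta$. Its spectrum is
$\{\pm k_1,\dots,\pm k_n\}$, where $n\geq2$ and no two $k_i$ are parallel.

Choose vectors $u,u'$ for which the ratios $t_i=k_i\cdot u'/k_i\cdot u$ are
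defined and distinct, say increasing. The polynomial of degree less than $n$
with the values $(-1)^i|\hat f(k_i)|^2|k_i\cdot u|^{1-n}$ at the $t_i$ has
$n-1$ real roots. Factoring it gives real vectors $b_0,\dots,b_{n-2}$ with
\[
|\hat f(k)|^2=\prod_{j=0}^{n-2}|k\cdot b_j|
\qquad\text{on the spectrum of }f.
\]

Fix $\beta>0$ and let $R\to\infty$. In this proof only, use the cutoff $\eta$
with $R^{-1/10}$ in place of $\eps$. Lemma \ref{lem:sp} gives the Fourier
coefficients of $\eta(y)e(R\beta y^2/2)$ on $[-\frac12,\frac12]$, with errors
of total size $O(R^{-1/10})$. In the main terms, replace each $\eta(t/R\beta)$
by an independent $\{0,1\}$-valued variable with that mean. Only $O(R^{9/10})$
of these are non-constant. By Hoeffding's inequality, some outcome changes the
sum by $O(R^{-1/20}\sqrt{\log R})$ uniformly. Thus there is a trigonometric
polynomial $g_\beta(y)=\eta(y)e(R\beta y^2/2)+o(1)$ whose non-zero coefficients
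all have modulus $(R\beta)^{-1/2}$. Put $g_{-\beta}=\overline{g_\beta}$ and
\[
F(z,y)=\sum_k\hat f(k)e(k\cdot z)\prod_{j\ge1}g_{k\cdot b_j}(y_j)
=f\Big(z+\frac R2\sum_{j\ge1}b_jy_j^2\Big)\prod_{j\ge1}\eta(y_j)+o(1).
\]
This polynomial is balanced by $(R^{2-n}b_0,0)$. It has the other properties
for large $R$.
\end{proof}

We quote one result from \cite{O1}.

\begin{lemma}[{\cite[Lemma 3.1]{O1}}]\label{lem:pack}
Let $k_1,\dots,k_n\in\Z^m\setminus\{0\}$ be pairwise non-parallel, with
$n\ge2$, and let $w_i>0$ satisfy $2\sum w_i<1$. Then there are $J\ge1$ and
$\theta_1,\dots,\theta_J\in\T^m$ such that the $2nJ$ closed arcs with centres
$\pm k_i\cdot\theta_j$ and lengths $w_i/J$ are pairwise disjoint.
\end{lemma}

\begin{proposition}\label{prop:pulse}
There are an absolute constant $\Lambda\in(1,1.007)$ and a fixed bounded set
$\Omega\subset\R$, which injects into $\R/\Z$, with the following property. For
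large $K$ there is a real Schwartz function $g$ with
\begin{equation}\label{eq:g}
|g(t)|\le(1-2\delta)\mathbf 1_{(0,\Lambda L)}(t)
+O\big(\eps^4(1+|t|/L)^{-2}\big)
\end{equation}
and $\hat g=\sqrt L\,a\,e(-\phi)$. Here $a$ is supported in $\Omega$ and
satisfies $0\le a\le1$, $a'\ll\eps^{-1}$ and $\int a^2=1-O(\eps)$. On $\{a>0\}$
we have $0\le\phi'\le\Lambda L$ and $\phi''\ll L$.
\end{proposition}

\begin{proof}
Suppose $F$ is balanced by $v$, and let $\theta\in\R^m$, $\tau>0$ and
$t_0\in\R$. Consider the real function whose Fourier transform is
\[
\sqrt L\sum_{k}\frac{\hat F(k)}{|\hat F(k)|}\,
\eta\Big(\frac{\xi-k\cdot\theta}{\tau\,k\cdot v}\Big)
e\Big(\frac{\sgn(k\cdot v)}8-\frac{L(\xi-k\cdot\theta)^2}{2\,k\cdot v}
-t_0\xi\Big),
\]
the sum being over the spectrum of $F$. By Lemma \ref{lem:sp}, its value at
$t_0+s$ is
\[
\eta\Big(\frac s{\tau L}\Big)F\Big(\theta s+\frac{vs^2}{2L}\Big)
+O_{F,v,\tau}\big(\eps^{-4}L^{-1}(1+|s|/L)^{-2}\big).
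\]
This piece occupies a time interval of length $\tau L$. It occupies the
frequency intervals with centres $k\cdot\theta$ and lengths $\tau|k\cdot v|$.

Take $F$ from Lemma \ref{lem:bal} and apply Lemma \ref{lem:pack} with the
weights $|k\cdot v|$. We get $J$ pieces with $\tau=1/J$, whose frequency
intervals are disjoint mod $1$ and have total length $\|F\|_2^2$. What remains
of $(0,\frac12)$ is a non-empty finite union of intervals, of total length at
most $4\delta$. Fill each such interval, together with its reflection, by a
piece with $F=\frac12\cos2\pi z$, $v=\frac1{16}$ and $\tau$ equal to $16$ times
its length. Place the time intervals of all the pieces consecutively, starting
at $0$, and let $g$ be the sum. Then $\Lambda=\sum\tau\le1+64\delta$, and the
claims can be read off from the two displays.
\end{proof}

In particular $|g|\le1-\delta$, and $g'\ll1$ by Bernstein's inequality.

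\section{A band-limited martingale}\label{sec:mart}

Let $\psi$ be the real function with $\hat\psi=\eta$. Then $\psi\gg1$ on
$[-\frac12,\frac12]$, and
\begin{equation}\label{eq:psi}
\psi(x)\ll\frac{\eps^{-1}}{1+x^2},\qquad
|\psi(x)+\psi(x+1)|+|\psi'(x)+\psi'(x+1)|\ll\frac1{1+x^2}.
\end{equation}
The second bound holds because $1+e(\xi)$ vanishes at $\pm\frac12$, so that the
second derivative of $\eta(\xi)(1+e(\xi))$ has bounded $L_1$ norm.

Let $\rs(n)=\pm1$ be the Rudin--Shapiro sequence \cite{Ru}. Splitting into
dyadic blocks gives
\begin{equation}\label{eq:rs}
\sum_{n_0<n\le n_0+x}\rs(n)e(n\vartheta)\ll\sqrt x
\end{equation}
uniformly in $\vartheta$ and in the integers $n_0,x\geq0$. Put
$\lambda_l=2^l\lambda_0$, where $\lambda_0$ is a fixed integer with
$|g'|\le\delta\lambda_0$.

\begin{proposition}\label{prop:mart}
There is an absolute constant $\gamma\in(0,\frac1{10})$ with the following
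property. Let $f\in\{0,g\}$ and $2\le l_0\le K$. Let $I$ be a closed interval
with integer endpoints and $|I|\ge\eps^{-3}$, and let $0<\nu_l\le\eps^2$. Let
$\sigma_l\in\{\pm1\}$ and $\varphi_l,\vartheta_l\in\T$ be independent and
uniform.

For $l_0\le l\le K$ one can choose a list of integers $j_1\le\dots\le j_{n_l}$
in $\lambda_lI$, as a function of $(\sigma_k,\varphi_k,\vartheta_k)_{k<l}$, so
that
\[
d_l(t)=\nu_l\sum_{n=1}^{n_l}\rs(n)\cos\big(2\pi(\varphi_l+n\vartheta_l)\big)
(-1)^{j_n}\psi(\lambda_lt-j_n)
\quad\text{and}\quad E_l=\frac{\nu_l^2n_l}{2\lambda_l}
\]
satisfy the following.
\begin{itemize}
\item[(i)] For every outcome we have $E_l\le|I|$, and for all $t\in\R$,
\[
\Big|\sigma_1f(t)+\sum_{l}\sigma_ld_l(t)\Big|\le1,\qquad |d_l(t)|\le1,\qquad
d_l(t)\ll\sum_{j\in\lambda_lI\cap\Z}\frac{\eps^{-1}}{1+(\lambda_lt-j)^2}.
\]
\item[(ii)] $\E E_l=(1+O(\eps))\gamma(1-\gamma)^{l-l_0}\int_I(1-f^2)$.
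\end{itemize}
\end{proposition}

\begin{proof}
Put $F_l=\sigma_1f+\sum_{l_0\le k\le l}\sigma_kd_k$ and $A_l=1-F_l^2$. At level
$l$ we give each integer $j\in\lambda_lI$ the multiplicity
\begin{equation}\label{eq:mult}
\big\lfloor\kappa^2\nu_l^{-2}\min(A_{l-1}(j/\lambda_l),\alpha_l)^2\big\rfloor .
\end{equation}
Here $\kappa$ is a small absolute constant, and $\alpha_l\in(0,1]$ is a
deterministic number chosen below.

\emph{Pointwise bounds.} We prove by induction that
\begin{equation}\label{eq:ind}
|d_l|\le A_{l-1}/100,\qquad |d_l'|\le\lambda_lA_{l-1}/100 .
\end{equation}
Suppose this holds below level $l$. Then for $k<l$ we have
$0.97\le A_k/A_{k-1}\le1.03$. Starting from $A_1\ge\delta$ and
$|F_1'|\le\lambda_1A_1$, we also get $|F_k'|\le\lambda_kA_k$. So $\log A_k$ is
$2\lambda_k$-Lipschitz.

Given $t$ and $t'$, let $k<l$ be maximal with $\lambda_k|t-t'|\le1$, and take
$k=1$ if there is none. Then $A_k(t')\asymp A_k(t)$ and
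$2^{l-k}\ll1+\lambda_l|t-t'|$. As $1.03/0.97<2^{1/4}$, it follows that
\[
A_{l-1}(t')\ll(1+\lambda_l|t-t'|)^{1/4}A_{l-1}(t).
\]
Hence the number of $n$ with $|j_n-\lambda_lt|\le x$ is
$\ll\kappa^2\nu_l^{-2}A_{l-1}(t)^2(1+x)^{3/2}$. Now sum by parts in $j$, on each
side of $\lambda_lt$. By \eqref{eq:rs} and the second bound in \eqref{eq:psi},
\[
|d_l(t)|+\lambda_l^{-1}|d_l'(t)|
\ll\kappa A_{l-1}(t)\sum_{x\ge1}x^{3/4-2}.
\]
This proves \eqref{eq:ind} if $\kappa$ is small. In particular $A_K>0$. By
\eqref{eq:rs} and \eqref{eq:mult}, the total coefficient of each
$\psi(\lambda_lt-j)$ is $O(1)$. Part (i) follows.

\emph{Choice of $\alpha_l$.} Put $R_l=(1-\gamma)^{l-l_0}\int_I(1-f^2)$, so that
$R_l\gg\eps^{1/4}|I|$. Take $\gamma=c_1\kappa^2C_1^{-2}$, where $c_1$ is a small
absolute constant and $C_1\geq\delta^{-1/2}$ is then chosen large. Write
$A=A_{l-1}$. We show by induction that
\begin{equation}\label{eq:pot}
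\Psi_l:=\E\int_I\sqrt{A}\le C_1R_l,
\end{equation}
and that some $\alpha_l\gg1$ satisfies
\begin{equation}\label{eq:alpha}
\frac{\kappa^2}{2\lambda_l}\,\E\sum_{j\in\lambda_lI\cap\Z}
\min(A(j/\lambda_l),\alpha_l)^2=\gamma R_l .
\end{equation}
Since $A\ge\delta\,0.97^K$, the rounding in \eqref{eq:mult} has relative error
$O(\eps)$. So \eqref{eq:alpha} gives (ii). For $l=l_0$, the bound
\eqref{eq:pot} follows from $A\ge\delta$.

Assume \eqref{eq:pot} at level $l$, and (ii) at the earlier levels. Averaging
over $\varphi_k,\vartheta_k$ gives
\begin{equation}\label{eq:var}
\E_{\varphi_k,\vartheta_k}\,d_k(t)^2
=\frac{\nu_k^2}2\sum_n\psi(\lambda_kt-j_n)^2 .
\end{equation}
The integral of this over $\R$ is $(1-O(\eps))E_k$. Its integral outside $I$ is
$O(\eps^{-2})$, by \eqref{eq:psi}. Therefore $\E\int_IA=R_l+O(K\eps|I|)$, which
lies in $[R_l/2,2R_l]$. H\"older's inequality and \eqref{eq:pot} now give
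$\E\int_IA^2\ge R_l/8C_1^2$.

The left side of \eqref{eq:alpha} is continuous in $\alpha_l$. It is
$\asymp\kappa^2\E\int_I\min(A,\alpha_l)^2$, since $\log A$ is
$\lambda_l$-Lipschitz. So \eqref{eq:alpha} has a solution if $c_1$ is small.
From $\min(A,\alpha_l)^2\le\alpha_l^{3/2}\sqrt A$ and \eqref{eq:pot} we get
$\alpha_l\ge c_2C_1^{-2}$. Here $c_2$, like $c_3$ below, is independent of
$C_1$.

The function $\sqrt{1-x^2}$ has second derivative $-(1-x^2)^{-3/2}$. By
\eqref{eq:ind} and \eqref{eq:var}, at each point of $I$ the conditional
expectation of $\sqrt A-\sqrt{A_l}$ is
$\gg\kappa^2\min(A,\alpha_l)^2A^{-3/2}$. This is at least $c_3\kappa^2\sqrt A$
where $A\le64C_1^{-2}$. Elsewhere $\sqrt A\le C_1A/8$, so those points
contribute at most $C_1R_l/4$ to $\Psi_l$. Hence
\[
\Psi_{l+1}\le\Psi_l-c_3\kappa^2\big(\Psi_l-C_1R_l/4\big)
\le\big(1-\tfrac34c_3\kappa^2\big)C_1R_l .
\]
For large $C_1$ we have $\gamma\le\frac34c_3\kappa^2$, which completes the
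induction.
\end{proof}

\section{Construction of the links}\label{sec:link}

Given distinct primes $p_1,\dots,p_K,r_1,\dots,r_K$, put
\[
Y=\prod_{l}\F_{p_l},\qquad W=\prod_l\big(\F_{p_l}^3\times\F_{r_l}^2\big),
\qquad H=Y\times W .
\]
An integer $b$ defines the character $(b\bmod p_l)_l$ of $Y$.

\begin{proposition}\label{prop:link}
There is an integer $T$, with $e^{K^2}\le T\le e^{O(K^2)}$, for which the
following holds. Outside any given set of $K^3$ primes one can choose distinct
primes $p_l,r_l\le e^{O(K)}$. One can then find real Schwartz functions
$X,X^\circ$ on $\R\times H$, a map $\lev:\hat W\to\{1,\dots,K\}$, and $h>0$ with
$h^2|H|=(1+O(e^{-cK}))T$, such that:
\begin{itemize}
\item[(L1)] The function $\mathcal E(t)=\max_u\max(|X(t,u)|,|X^\circ(t,u)|)$
satisfies $\sum_{n\in\Z}\mathcal E(t+nT)\le1+\eps$.
\item[(L2)] For each $(\mu,\omega)\in\hat Y\times\hat W$ we have
$\hat X(\cdot,\mu,\omega)=h\,a\,e(-\phi)$, with $0\le a\le1$ and
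$a'\ll\eps^{-1}$. On $\{a>0\}$ we have $0\le\phi'\le T$ and $|\phi''|\le T$.
\item[(L3)] For each $l$ and $\xi\in\R$, there is at most one integer $b$ such
that $\hat X(\xi-b,b,\omega)\ne0$ for some $\omega$ of level $l$.
\item[(L4)] We have $\hat X^\circ=\hat X\mathbf 1_{\lev(\omega)=1}$. Moreover
$\|X\|^2=(1+O(e^{-cK}))T$ and $\|X-X^\circ\|^2\le T/100$.
\end{itemize}
\end{proposition}

The proof occupies this section.

\subsection{Blocks and addresses}
Put $G=\eps^{-4}$ and $M=L^{12}$. Let
\[
\rho_1=1,\qquad\rho_l=(\Lambda-1)\gamma(1-\gamma)^{l-2}\quad(l\ge2),\qquad
D_l=\lfloor\rho_lG\rfloor .
\]
A \emph{word} $\bw$ is a string of $K$ letters
$(z_k,o_k)\in\Z/G\Z\times\Z/2\Z$. Let $\Sigma_k\in[0,G)$ represent
$z_k+\dots+z_K$, and put $\Sigma_{K+1}=0$. The \emph{level} of $\bw$ is the
largest $k\le K$ with $\Sigma_k<D_k$. It exists because $D_1=G$.

Let $\Pi_l$ be the proportion of words of level at most $l$. For a random word
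the $\Sigma_k$ are independent and uniform. So a proportion $\Pi_lD_l/G$ of the
words has level exactly $l$, and
\begin{equation}\label{eq:sumrho}
\sum_{l\le K}\rho_l\Pi_l=1+O(\eps).
\end{equation}

A \emph{block} is a pair $(\bw,m)$ with $1\le m\le M$, and its level is that of
$\bw$. There are $B=(2G)^KM$ blocks. By Ingham's theorem we can choose the
primes so that
\begin{equation}\label{eq:primes}
2G\le r_l\le(1+\eps)2G,\qquad
M2^{l-1}\lceil G/D_l\rceil\le p_l^3=(1+O(\eps))M2^{l-1}/\rho_l .
\end{equation}
For each $l$, attach to every block a vector $\bm_l\in\F_{p_l}^3$ which is a
fixed injective function of
$(m,o_1,\dots,o_{l-1},\lfloor\Sigma_1/D_l\rfloor)$.

The \emph{alternative} to the $k$th letter of $\bw$ is $(z_k',o_k+1)$, where
\[
z_k'=(\Sigma_1\bmod D_k)-\Sigma_{k+1}
\]
and the residue is taken in $[0,D_k)$. For $S\subset\{1,\dots,K\}$, let $\bw^S$
be the word with the alternative letters in the positions of $S$.

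\begin{lemma}\label{lem:address}
Suppose $(\bw,m)$ has level at most $l$, and $\max S=l$. Then $\bw^S$ has level
$l$, and the pair $(\bw^S,\bm_l)$ determines both the block and $S$.
\end{lemma}

\begin{proof}
The $k$th partial sum of $\bw^S$ is $\Sigma_k\ge D_k$ for $k>l$, and is
$\Sigma_1\bmod D_l$ for $k=l$. So its level is $l$. Together with $\bm_l$, this
gives $\Sigma_1$, $m$ and $o_1,\dots,o_{l-1}$. Comparing these bits with $\bw^S$
gives $S$, and hence every $o_k$. Finally we recover $\Sigma_2,\Sigma_3,\dots$
in turn. Modulo $G$ we have $\Sigma_{k+1}=\Sigma_k-z_k$ if $k\notin S$, and
$\Sigma_{k+1}=(\Sigma_1\bmod D_k)-z_k'$ if $k\in S$.
\end{proof}

\subsection{Strips}
A \emph{cell} is an interval of length $\ell=\eps^{-10}$ with integer
endpoints. Its \emph{core} is obtained by removing $\eps^{-3}$ from each end.
A strip of type $1$ consists of $\lceil\Lambda L/\ell\rceil$ consecutive cells
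starting at $0$, and carries $f=g$. A strip of type $l_0\ge2$ consists of
$\lceil\rho_{l_0}L/\gamma\ell\rceil$ cells, and carries $f=0$. In both cases a
strip of type $l_0$ has length $(1+O(\eps))L\sum_{l=l_0}^\infty\rho_l$.

Give each block a strip whose type is the level of the block. Translate the
strips so that they tile an interval $[0,T]$. By \eqref{eq:sumrho} we have
$T=(1+O(e^{-cK}))LB$, and $T$ does not depend on the primes. Define $h$ and
$\nu_l$ by
\[
h^2|H|=(1+\sqrt\eps)LB,\qquad
\nu_l=2^l\lambda_lh\prod_kr_k^{1/2}\prod_{i\ne l}p_i^2 .
\]
By \eqref{eq:primes},
\begin{equation}\label{eq:nu}
\nu_l^2=\big(1+\sqrt\eps+O(K\eps)\big)2^{l+1}\lambda_l^2\rho_lL/p_l ,
\end{equation}
and in particular $\nu_l\le\eps^2$.

In a strip of type $l_0$ we apply Proposition \ref{prop:mart} to each core,
starting at level $\max(l_0,2)$. Since $\int g^2=(1-O(\eps))L$, the sum of
$\E E_l$ over the cells of the strip is $(1+O(\eps))\rho_lL$, whatever the
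type.

We now make the phases depend on a point $w=(w_l)\in\prod\F_{p_l}$. A
\emph{node} of level $l$ is a pair consisting of a cell of the strip and a sign
pattern $(\sigma_1,\dots,\sigma_{l-1})$. Give every node an independent uniform
pair $(\varphi,\vartheta)\in\T^2$, and order the nodes of each level.
Proceeding by induction on $l$, use at each node the phases
\begin{equation}\label{eq:phases}
\varphi_l=\varphi+n^*\lambda_lw_l/p_l,\qquad
\vartheta_l=\vartheta+\lambda_lw_l/p_l ,
\end{equation}
where $n^*$ is the sum of the list lengths $n_l$ over the preceding nodes of
level $l$. These lengths are determined by the earlier levels. So for each
fixed $w$, the phases \eqref{eq:phases} are again independent and uniform.

For fixed $w$, the quantity $2^{1-l}\sum_{\text{nodes}}E_l$ is thus a sum of
$O(L/\ell)$ independent variables in $[0,\ell]$, one for each cell. By
Hoeffding's inequality, it differs from its mean by more than $\eps^2L$ with
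probability at most $2\exp(-c\eps^{-16})$. There are only $e^{O(K^2)}$ choices
of $w$, $l$ and the type. We may therefore fix all the pairs
$(\varphi,\vartheta)$ so that this quantity is always $(1+O(\eps))\rho_lL$. By
\eqref{eq:nu}, we then always have
\begin{equation}\label{eq:count}
\sum_{\text{nodes}}n_l=\big(1-\sqrt\eps+O(K\eps)\big)\frac{p_l}{2\lambda_l}.
\end{equation}

For $l\geq2$, write $d_l(t;\sigma,w)$ for the sum of the functions $d_l$ over
the cells of the strip. It depends only on $\sigma_1,\dots,\sigma_{l-1}$ and
$w_2,\dots,w_l$. For a strip of type $1$ we also put
$d_1(t;\sigma,w)=(\frac{w_1}{p_1})g(t)$.

Once $w_2,\dots,w_{l-1}$ are fixed, the $n$th term at a node has the
frequencies $\pm\lambda_l(n^*+n)$ in $w_l$. By \eqref{eq:count}, these are
non-zero and distinct mod $p_l$ for all terms at all nodes. They lie in the set
$\mathcal M_l$ of integers congruent mod $p_l$ to some $\lambda_ln$ with
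$|n|\le(1-\frac12\sqrt\eps)p_l/2\lambda_l$. Distinct elements of $\mathcal M_l$
differ by at least $\lambda_l$.

\subsection{Two character sums}
Identify the $2G$ letters with distinct elements of $\F_{r_k}$. To a letter
$\mathsf z$ attach the function $(x_1,x_2)\mapsto(\frac{x_1+\mathsf zx_2}{r_k})$
on $\F_{r_k}^2$. By the evaluation of Gauss sums, its Fourier coefficients have
modulus $r_k^{-1/2}$ at the points $(u,\mathsf zu)$ with $u\ne0$, and vanish
elsewhere.

Say that $\omega\in\hat W$ \emph{spells} a word if, for every $k$, its component
in $\F_{r_k}^2$ is such a point for the $k$th letter. Let $\lev(\omega)$ be the
level of that word. If $\omega$ spells no word, put $\lev(\omega)=K$.

The second sum turns the values of a function into its Fourier coefficients.

\begin{lemma}\label{lem:mask}
Let $\bm\in\F_p^3$. For $(y,v)\in\F_p\times\F_p^3$ put $w=y+\bm\cdot v$ and, if
$v_2\ne0$, put $s=(v_1+wv_3)/v_2$. Suppose $\sum_s\Phi(w,s)=0$ for every $w$.
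Given $(\mu,u)\in\F_p\times\F_p^3$, let $u'=u-\mu\bm$. Then the Fourier
coefficient of $\Phi(w,s)\mathbf 1_{v_2\ne0}$ at $(\mu,u)$ is zero if $u_1'=0$.
Otherwise it equals
\[
p^{-2}e(-\mu w_0/p)\Phi(w_0,s_0),\qquad w_0=u_3'/u_1',\quad s_0=-u_2'/u_1' .
\]
\end{lemma}

\begin{proof}
Use $(w,s,v_2,v_3)$ as coordinates. We have
\[
\mu y+u\cdot v=\mu w+(u_1's+u_2')v_2+(u_3'-u_1'w)v_3 .
\]
The sum over $v_3$ gives $p\mathbf 1_{u_3'=u_1'w}$. The sum over $v_2\ne0$ gives
$p\mathbf 1_{u_1's+u_2'=0}-1$. Any term independent of $s$ disappears on summing
against $\Phi$.
\end{proof}

\subsection{Definition of $X$}
Fix a block. On the $i$th factor $\F_{p_i}\times\F_{p_i}^3$ of $H$, define $w_i$
and $s_i\in[0,p_i)$ as in Lemma \ref{lem:mask}, with $\bm=\bm_i$. Call this
factor \emph{live} if $v_2\ne0$, $w_i\ne0$ and $s_i<2^K\lfloor p_i/2^K\rfloor$.
If it is live, let $\zeta_{i,1},\dots,\zeta_{i,K}\in\{\pm1\}$ encode the last
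$K$ binary digits of $s_i$. Otherwise let them all be $0$.

For $\beta\in\{\pm1\}^K$ put
\[
\sigma_1=\Big(\frac{w_1}{p_1}\Big)\beta_1\zeta_{1,1},\qquad
\sigma_k=\beta_k\prod_{i\le k}\zeta_{i,k}\quad(k\ge2),\qquad
Z_l=\prod_{i<l}\zeta_{i,i}\zeta_{i,l}\prod_{i>l}\zeta_{i,i}.
\]
Let $\chi_k$ and $\chi_k'$ be the functions attached to the $k$th letter of the
block and to its alternative. For each $l$ at least the level of the block,
define
\begin{equation}\label{eq:Xl}
X_l=Z_l\sum_{\beta\in\{\pm1\}^K}\beta_l\,d_l(t;\sigma,w)
\prod_{k=1}^K\frac{\chi_k+\beta_k\chi_k'}2 ,
\end{equation}
with $d_l$ translated to the strip of the block. This is understood to be $0$
when $Z_l=0$. Let $X$ be the sum of the $X_l$ over all blocks and levels. Let
$X^\circ$ be the sum of the terms with $l=1$.

\begin{proof}[Proof of Proposition \ref{prop:link}]
For real numbers we have
\begin{equation}\label{eq:max}
\Big|\frac{x+y}2\Big|+\Big|\frac{x-y}2\Big|=\max(|x|,|y|).
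\end{equation}
So the products over $k$ in \eqref{eq:Xl} have absolute sum at most $1$. If all
factors are live, put $\zeta=\prod_i\zeta_{i,i}$. Then
$Z_l\beta_l=\zeta\sigma_l$ for $l\ge2$, and $Z_1\beta_1d_1=\zeta\sigma_1g$. If
the $i$th factor is not live, only level $i$ can survive. In either case,
Proposition \ref{prop:mart}(i) shows that one cell, together with the pulse $g$
of its own strip if there is one, contributes at most $1$.

At a point of that cell, all other cores are at distance at least $\eps^{-3}$.
They contribute $O(\eps^2)$ in total, by Proposition \ref{prop:mart}(i). All
other pulses contribute $O(\eps^4)$, by \eqref{eq:g}. These bounds use absolute
values, and they remain true when the strips are repeated with period $T$. This
proves (L1).

Next we compute $\hat X_l$ for one block, starting with $l\ge2$. Expanding the
product over $k$ gives
\[
X_l=\sum_S Z_l\,\E_\beta\Big[\beta_ld_l\prod_{k\in S}\beta_k\Big]
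\prod_{k\notin S}\chi_k\prod_{k\in S}\chi_k' .
\]
Only sets with $\max S=l$ occur. The term $S$ is supported on characters
$\omega$ spelling $\bw^S$, and the Gauss sums contribute $\prod r_k^{-1/2}$.

The function $X_l$ has mean zero in $s_i$ for every $i\ne l$. Indeed, it changes
sign with $\zeta_{i,l}$ if $i<l$, and with $\zeta_{i,i}$ if $i>l$. By Lemma
\ref{lem:mask}, the Fourier transform in each of these factors is either zero,
or fixes $(w_i,s_i)$ and contributes a factor of modulus $p_i^{-2}$.

On the $l$th factor, $X_l$ depends only on $w_l$. So its frequency there has the
form $(\mu_l,\mu_l\bm_l)$. The value of $\mu_l$ is non-zero, lies in
$\mathcal M_l$, and selects one term at one node. The node prescribes
$\sigma_1,\dots,\sigma_{l-1}$, and hence $\beta_1,\dots,\beta_{l-1}$. The
average over $\beta$ therefore contributes $\pm2^{1-l}$. By the definition of
$\nu_l$, each function $\hat X_l(\cdot,\mu,\omega)$ is either zero or a
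unimodular multiple of
\begin{equation}\label{eq:atom}
h\,\eta(\xi/\lambda_l)e(-t_0\xi),\qquad 0\le t_0\le T .
\end{equation}
By \eqref{eq:count}, the number of pairs $(\mu,\omega)$ for which it is non-zero
is
\[
(1+O(\sqrt\eps))\,2^{l-1}\frac{p_l}{\lambda_l}\prod_kr_k\prod_{i\ne l}p_i^4 .
\]
With \eqref{eq:primes} this gives
\begin{equation}\label{eq:energy}
\|X_l\|^2=(1+O(\sqrt\eps))\rho_lL .
\end{equation}

For $l=1$ the computation is the same, except that every $\mu_1\ne0$ occurs,
with a Gauss sum of modulus $p_1^{-1/2}$. In place of \eqref{eq:atom} we get a
modulation of $L^{-1/2}\hat g$, multiplied by a constant of modulus
\[
L^{1/2}p_1^{-1/2}\prod_kr_k^{-1/2}\prod_{i>1}p_i^{-2}
=\big(1-\tfrac12\sqrt\eps+O(K\eps)\big)h\le h .
\]
Again \eqref{eq:energy} holds.

A character in the support of one of these terms determines the word $\bw^S$,
and hence $l=\lev(\omega)$. It also determines $\bm_l$, because $\mu_l\ne0$. By
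Lemma \ref{lem:address}, it determines the block and $S$. So the terms of $X$
are supported on disjoint sets of characters of $H$. This proves (L2) and the
formula for $\hat X^\circ$. There are $\Pi_lB$ blocks of level at most $l$. The
rest of (L4) now follows from \eqref{eq:energy}, \eqref{eq:sumrho} and
$\sum_{l\ge2}\rho_l<0.007$.

Finally, suppose $\hat X(\xi-b,b,\omega)\ne0$. If $\omega$ has level $1$, then
$\xi-b\in\Omega$. If it has level $l\ge2$, then $b\in\mathcal M_l$ and
$|\xi-b|<\lambda_l/2$. Either condition determines $b$, which proves (L3).
\end{proof}

\section{Proof of Proposition \ref{prop:adm}}\label{sec:ring}

\subsection{A cycle of links}
Take $K$ links with disjoint sets of primes, indexed by $i$ mod $K$. From now
on $X_i,X_i^\circ,H_i,h_i,\mathcal E_i$ refer to the $i$th link. We distribute
the coordinates of the groups among $K$ \emph{directions}:
\begin{itemize}
\item the coordinates of $Y_i$ go to direction $i$;
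\item the three coordinates of each $\F_p^3$ in $W_i$ go to $i+1$, $i+2$,
$i+3$;
\item the two coordinates of each $\F_r^2$ in $W_i$ go to $i+1$, $i+2$.
\end{itemize}
Put $N_0=T^K\prod|H_i|\le e^{O(K^3)}$. Given a prime $q>N_0$, adjoin a factor
$\F_q$ to $W_K$ and send it to direction $1$. Multiply $X_K$ and $X_K^\circ$ by
the Legendre symbol on this factor. All the conclusions of Proposition
\ref{prop:link} about these functions persist, with $h_K$ replaced by
$h_K/\sqrt q$.

No direction receives the same prime twice. Let $Q_i$ be the product of the
primes in direction $i$. Put $N_i=TQ_i$ and $N=\prod N_i=N_0q$. For
$\mathbf n\in\Z^K$, give the coordinate $\F_p$ in direction $i$ the value
$n_i(Q_i/p)^{-1}\bmod p$. This defines points $\pi_i(\mathbf n)\in H_i$.

The character $e(\sum b_in_i/Q_i)$ has frequency $b_i\bmod p$ in that
coordinate. Its component on $Y_i\times W_i$ is therefore
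$(b_i,\omega_i(\mathbf b))$, where $\omega_i(\mathbf b)$ depends only on
$b_{i+1},b_{i+2},b_{i+3}$.

Evaluating $X_i$ and $X_i^\circ$ at $(n_i/Q_i,\pi_i(\mathbf n))$, define
\[
\mathcal X(\mathbf n)=\sum_{\substack{U\subset\{1,\dots,K\}\\|U|\le K/24}}
\ \prod_{i\in U}\frac{X_i-X_i^\circ}2\prod_{i\notin U}\frac{X_i+X_i^\circ}2 .
\]
Without the restriction on $U$ this would be $\prod X_i$. By \eqref{eq:max},
the restricted sum still satisfies
\begin{equation}\label{eq:bounded}
|\mathcal X(\mathbf n)|\le\prod_i\mathcal E_i(n_i/Q_i).
\end{equation}

Let $\mathcal C(\mathbf b)=\{i:\lev\omega_i(\mathbf b)\ne1\}$. Let
$\mathfrak m(j)$ be the probability that $j$ fair coins show at most $K/24$
heads. Poisson summation and (L4) give
\begin{equation}\label{eq:poisson}
\hat{\mathcal X}(\theta_1,\dots,\theta_K)=\sum_{\mathbf b\in\Z^K}
\mathfrak m(|\mathcal C(\mathbf b)|)
\prod_iQ_i\hat X_i\big(Q_i\theta_i-b_i,b_i,\omega_i(\mathbf b)\big).
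\end{equation}
Call $\mathbf b$ \emph{good} if $|\mathcal C(\mathbf b)|<K/6$.

\begin{lemma}\label{lem:unique}
At any point, \eqref{eq:poisson} has at most $K^3$ non-zero terms, and at most
one of them is good.
\end{lemma}

\begin{proof}
In a non-zero term, (L3) shows that $b_i$ is determined by the level of
$\omega_i(\mathbf b)$. So $b_i$ takes at most $K$ values, and it is determined
by $b_{i+1},b_{i+2},b_{i+3}$. Going round the cycle, any three consecutive
coordinates determine $\mathbf b$. This proves the first claim.

Suppose $\mathbf b$ and $\mathbf b'$ are good and give non-zero terms. Then
$|\mathcal C(\mathbf b)\cup\mathcal C(\mathbf b')|<K/3$, so three consecutive
indices lie outside this union. At these indices both levels are $1$, so
$b_i=b_i'$. Hence $\mathbf b=\mathbf b'$.
\end{proof}

If $\mathbf b$ is not good, then $\mathfrak m(|\mathcal C(\mathbf b)|)\le e^{-cK}$.
Also $\prod Q_ih_i=(1+O(e^{-cK}))\sqrt N$, because $\prod Q_i=\prod|H_i|$. By
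(L2) and Lemma \ref{lem:unique}, we have uniformly on $\T^K$
\begin{equation}\label{eq:array}
N^{-1/2}\hat{\mathcal X}=A\,e(-\Phi)+O(e^{-cK}).
\end{equation}
Where a good term is non-zero, we take
\[
A=\mathfrak m(|\mathcal C(\mathbf b)|)\prod_ia_i(Q_i\theta_i-b_i),\qquad
\Phi=\sum_i\phi_i(Q_i\theta_i-b_i),
\]
with $a_i,\phi_i$ the amplitudes and phases of that term from (L2). Elsewhere
$A=0$. Since $A$ is the supremum of these products over good $\mathbf b$, it is
$O(Q_i/\eps)$-Lipschitz in $\theta_i$.

We have $\mathfrak m(j)=1$ for $j\le K/24$. Unfolding the sum over $\mathbf b$
gives
\begin{equation}\label{eq:mass}
\int_{\T^K}A^2\ge\sum_{|\mathcal C|\le K/24}\ \prod_{i\in\mathcal C}
\frac{\|X_i-X_i^\circ\|^2}{h_i^2|H_i|}
\prod_{i\notin\mathcal C}\frac{\|X_i^\circ\|^2}{h_i^2|H_i|}\ge1-O(e^{-cK}).
\end{equation}
The last step uses (L4) and Hoeffding's inequality, as $\frac1{100}<\frac1{24}$.

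\subsection{Reduction to one variable}
Put $M_i=N_1\cdots N_{i-1}$, and let $x_n$ be the sum of $\mathcal X(\mathbf n)$
over all $\mathbf n$ with $\sum M_in_i=n$. This equation determines $n_1$ mod
$N_1$. Given $n_1$, it determines $n_2$ mod $N_2$, and so on. Thus
\eqref{eq:bounded} and (L1) give $|x_n|\le(1+\eps)^K$.

We have $\hat x(\theta)=\hat{\mathcal X}(M_1\theta,\dots,M_K\theta)$. Let $a$
and $\phi$ be the restrictions of $A$ and $\Phi$ to this curve. Then $a$ is
$O(N/\eps T)$-Lipschitz. On $\{a>0\}$ the good $\mathbf b$ is locally constant,
so (L2) gives
\[
0\le\phi'\le\sum_iM_iN_i\le(1+\eps)N,\qquad \phi''\ll N^2/T .
\]
As $T\ge e^{K^2}$, these bounds are stronger than (A3) requires.

It remains to transfer \eqref{eq:mass} to the curve. Take
$(\theta_1,\dots,\theta_K)$ uniform in $[0,1)^K$. Put $\theta_K'=\theta_K$ and
$\theta_i'=(\lfloor N_i\theta_i\rfloor+\theta_{i+1}')/N_i$ for $i<K$. Then
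$\theta_1'$ is uniform, $\theta_i'\equiv M_i\theta_1'$ mod $1$, and
$|\theta_i'-\theta_i|\le1/N_i$. Hence
\[
\int_0^1a=\int_{\T^K}A+O(K/\eps T)\ge1-O(e^{-cK}).
\]
Together with \eqref{eq:array}, this shows that $x$ is
$(N,e^{-c_0K})$-admissible if $c_0$ is small enough. \qed

\section{Proof of Proposition \ref{prop:round}}\label{sec:round}

We use two random choices. The first makes the Fourier transform nearly
unimodular. The second rounds the coefficients, as in the work of K\"orner
\cite{Ko} and Kahane \cite{Ka}.

\subsection{A global phase}
For each component of $\{a>0\}$ on which $a$ reaches $\Delta$, take the convex
hull of its points with $a\ge\Delta$. By (A3), these intervals are at least
$\Delta^{-2}/N$ apart. Let $\tau=\phi'$ on them. Extend $\tau$ linearly between
them, and by constants to the ends of $[0,\frac12]$. Then
$0\le\tau\le(1+\Delta)N$, and $\tau$ is $O(\Delta^2N^2)$-Lipschitz.

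There is a continuous function $\Phi$, congruent to $\phi$ mod $1$ on the
intervals, with $\Phi'=\tau+O(\Delta^2N)$. Indeed, the discrepancy to be made up
across each gap is at most $1$. Since $a<\Delta$ off the intervals,
\begin{equation}\label{eq:global}
N^{-1/2}\hat x=a\,e(-\Phi)+O(\Delta)\qquad\text{on }[0,\tfrac12].
\end{equation}

\subsection{Raising the amplitude}
Put $\ell=\Delta^{-1/2}/N$. Let $w$ be the trapezoid equal to $1$ on $[0,1]$
and supported on $[-1,2]$. With independent uniform $u_j\in[0,1]$, set
$\Gamma(\theta)=\sum_ju_jw(\theta/\ell-j)$. This function is
$O(1/\ell)$-Lipschitz, and each $\Gamma(\theta)$ is uniform mod $1$.

Let $\alpha:[0,1]\to[0,\pi]$ be the inverse of $x\mapsto\sin x/x$. It is
H\"older continuous with exponent $\frac12$, and $\alpha(1)=0$. Define
\[
V(\theta)=\exp\Big(i\alpha(a(\theta))
\big(4\operatorname{dist}(\Gamma(\theta),\Z)-1\big)\Big).
\]
Then $|V|=1$, $\E V=a$ and $V-a\ll\sqrt{1-a}$.

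Split the integral
\[
\sqrt N\int_0^{1/2}(V-a)\,e(n\theta-\Phi)\ud\theta
\]
at the multiples of $\ell$. The pieces have mean zero, and those in any one
residue class mod $3$ are independent. By Cauchy--Schwarz, they have
deterministic bounds whose squares sum to $O(N\ell\int(1-a))=O(\Delta^{1/2})$.
By Hoeffding's inequality we can fix the $u_j$ so that the integral is
$O(\Delta^{1/5})$ for all $|n|\le2N$.

Let $U=Ve(-\Phi)$, modified within distance $\ell$ of $0$ and $\frac12$ so that
$U(0)=U(\frac12)=1$. We do this by multiplying by a unimodular
$O(1/\ell)$-Lipschitz factor. Extend $U$ and $\tau$ to $\T$ by
$U(-\theta)=\overline{U(\theta)}$ and $\tau(-\theta)=\tau(\theta)$. The
regularity of $a$, $\Gamma$ and $\Phi$ gives, for all $\theta\in\T$,
\begin{equation}\label{eq:local}
U(\theta-s)=U(\theta)e(\tau(\theta)s)+O(\Delta^{3/10})
\qquad\text{for }|s|\le s_0:=\Delta^{-1/5}/N .
\end{equation}
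Now put
\[
y_n=x_n+2\sqrt N\,\mathrm{Re}\int_0^{1/2}
\big(U-a\,e(-\Phi)\big)e(n\theta)\ud\theta .
\]
The modification at the endpoints contributes $O(\ell\sqrt N)$. So
$|y_n|\le1+O(\Delta^{1/5})$ for $|n|\le2N$. By \eqref{eq:global}, the Fourier
transform of $y\in\ell^2(\Z)$ is $\hat y=\sqrt N(U+O(\Delta))$.

\subsection{Truncation and rounding}
Let $k$ be the trapezoid on $\R$ which equals $1$ on $[0,(1+\Delta)N]$ and falls
to $0$ over a distance $\Delta^{1/10}N$ on each side. Then
$\|\hat k\|_1\ll\log(1/\Delta)$ and $\int_{|s|>s_0}|\hat k|\ll\Delta^{1/10}$.
Since $k(\tau(\theta))=1$, \eqref{eq:local} gives
\[
\sum_nk(n)y_ne(-n\theta)=\int_\R\hat k(s)\hat y(\theta-s)\ud s
=\sqrt N\big(U(\theta)+O(\Delta^{1/10})\big)
\]
for every $\theta$. Translate the sequence $k(n)y_n$, pad it with zeros and
divide it by $1+O(\Delta^{1/5})$. We obtain $z\in[-1,1]^{N'}$ with
$|\hat z|=(1+O(\Delta^{1/10}))\sqrt{N'}$ everywhere. By Parseval's identity,
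\[
\sum_n(1-z_n^2)\ll\Delta^{1/10}N .
\]

Choose independent signs $a_n$ with $\E a_n=z_n$. The sum above is their total
variance. Apply Bernstein's tail inequality at $10N'$ equally spaced points,
which control the maximum of a polynomial of degree less than $N'$. For some
choice of the signs,
\[
\max_\theta\Big|\sum_n(a_n-z_n)e(-n\theta)\Big|
\ll\sqrt{\Delta^{1/10}N\log N}+\log N\ll\Delta^{1/25}\sqrt N .
\]
The Littlewood polynomial with coefficients $a_n$ has $D(P)\ll\Delta^{1/25}$.
This proves Proposition \ref{prop:round}, and with it Theorem \ref{main}. \qed

\end{document}
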